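\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\title{Extremality of the Green current for non-invertible rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a dominant rational self-map of a projective manifold whose dynamical degrees satisfy $\lambda_1^2>\lambda_2$. We show that a Green current of $f$ is extremal among all positive closed currents if and only if $f$ is not semi-conjugate to a map of degree $\lambda_1$ on a curve. This applies to every algebraically stable map of $\PP^2$ with an indeterminacy point. For surface maps of small topological degree, the Green current is always extremal.
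\end{abstract}

\noindent\textbf{MSC:} 37F80, 32U40, 32H50\\
\noindent\textbf{Keywords:} Rational map, Green current, extremal current, invariant fibration.

\section{Introduction}

We consider dominant rational self-maps $f$ of a complex projective manifold, and we denote by $\lambda_1,\lambda_2$ their first two dynamical degrees. The \emph{Green current} of $f$ is a positive closed $(1,1)$-current $T$, with $f^*T=\lambda_1T$, which describes the distribution of the preimages of a generic hypersurface. Our aim is to decide when $T$ is \emph{extremal}, that is, when every closed current $S$ with $0\le S\le T$ is a multiple of $T$. This is the analogue of irreducibility for a hypersurface.

Extremality was proved by Forn{\ae}ss and Sibony for H\'enon maps \cite{FS}, and later for many other invertible maps, also in higher bidegree (see \cite{Si,Gu1,DTV}). Invertibility is used to write any $S\le T$ as a pull-back by $f^n$. For a non-invertible map, the argument only gives extremality among \emph{invariant} currents; see \cite[\S 4.3.2]{Gu2} and \cite{DDG}. To our knowledge, the general question was open even for surface maps of small topological degree ($\lambda_2<\lambda_1$).

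The Green current of a non-invertible map can indeed split. For the polynomial maps of $\C^2$ studied in \cite{DDS} and \cite{Vi}, it is, near infinity, an average of closed currents indexed by the itineraries of a shift or a subshift. It also splits globally when it is the pull-back of a measure by an invariant fibration over a curve.

We show here that, when $\lambda_1^2>\lambda_2$, fibrations account for all global splittings: $T$ fails to be extremal exactly when $f$ is semi-conjugate to a map of degree $\lambda_1$ on a curve (Theorem \ref{main}). The dimension is arbitrary. We assume no laminarity and no regularity of the potentials, and $T$ may be carried by a pluripolar set. Holomorphic endomorphisms of $\PP^k$, for which $\lambda_1^2=\lambda_2$, are not covered.

The main tool is a Sobolev space $\HH$ generated by the potentials of the currents which are cohomologous to $T$ on every blow-up. The use of all blow-ups at once, and the vanishing of the self-intersection of the invariant class, come from \cite{BFJ}. Functions $u$ for which $du\wedge d^cu$ is bounded by a closed current were introduced in \cite{DS}. For smooth semi-positive forms in a class of numerical dimension one, Koike \cite{Ko} showed that non-uniqueness produces a fibration or Levi-flat hypersurfaces; we need an alternative of this kind for singular currents. We also use a version of the triple point theorem for harmonic measure \cite{EFS,Ts}, which we prove by a blow-up argument in the manner of \cite{TV}.

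We first construct $\HH$. We then show that it gives a fibration, or a holomorphic $1$-form, or a metric space which embeds in the real line. In the last case, a finite group acts on the currents $S\le T$ through a group of order at most two. We apply this to the Galois group of $f^2$, and find that every $S\le T$ is a pull-back, as if $f$ were invertible. We end with examples.

\section{Currents with vanishing self-intersection}
\subsection{Currents, models and triple points}

Apart from curves, our manifolds are connected, projective and of dimension $k\ge2$. Currents have bidegree $(1,1)$ unless stated otherwise. On a manifold $Y$ we fix a K\"ahler form $\omega$ with integral class. We write $\{R\}$ for the class of a closed current $R$, and $\|R\|=\int R\wedge\omega^{k-1}$. The operator $J$ on $1$-forms is defined by $J\,du=d^cu$. We normalize the volume so that
$$du\wedge d^cv\wedge\omega^{k-1}=\langle du,dv\rangle\,dV,\qquad dd^cu\wedge\omega^{k-1}=\Delta u\,dV,$$
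and we set $\EE(u,v)=\int\langle du,dv\rangle\,dV$. For classes, $a\le b$ means that $b-a$ is pseudo-effective.

A positive closed current is \emph{diffuse} if it gives no mass to hypersurfaces. It is then determined by its restriction to any non-empty Zariski open set. If $p:Y'\dashrightarrow Y$ is dominant and $R$ is diffuse, $p^\circ R$ denotes the diffuse part of $p^*R$. This operation is compatible with composition. When $p$ is holomorphic, $p_*p^\circ R=(\deg p)R$, and $p^*R-p^\circ R$ is a real divisor contracted by $p$.

A \emph{model} of $Y$ is a manifold $Y'$ with a birational morphism $\pi:Y'\to Y$. On a model we keep the notation $R$ for $\pi^\circ R$, $\omega$ for $\pi^*\omega$, and $D$ for the strict transform of a prime divisor $D$. We put $q(a,b)=a\cdot b\cdot\omega^{k-2}$. We use three standard facts.
\begin{itemize}
\item[(A)] A real divisor which is contracted by a generically finite morphism and has zero class is zero. This is the negativity lemma \cite[Lemma 3.39]{KM}, applied to the Stein factorization.
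\item[(B)] On any model, $q(\{R\},b)\ge0$ if $R$ is diffuse and $b\geq0$. Indeed $\{R\}$ is a limit of push-forwards of K\"ahler classes by modifications \cite[\S2]{Bo}.
\item[(C)] If $a$ is a class on a model with $a\cdot\omega^{k-1}=0$, then $q(a,a)\le q(\pi_*a,\pi_*a)\le0$, and the last inequality is strict unless $\pi_*a=0$. This is the Hodge index theorem.
\end{itemize}

Let $T\ne0$ be diffuse. A \emph{first integral} of $T$ is a non-constant rational function $\varphi$ such that $d\varphi\wedge T=0$ on a non-empty Zariski open set. For a holomorphic $1$-form $\eta$, the equality $\eta\wedge\bar\eta\wedge T=0$ implies $\eta\wedge T=0$, by the Cauchy--Schwarz inequality. Writing $T$ in a local frame, one sees that
\begin{equation}\label{prop}
\eta\wedge T=\eta'\wedge T=0\quad\Longrightarrow\quad\eta\wedge\eta'=0
\end{equation}
for rational $1$-forms $\eta,\eta'$. If moreover they are closed and $\eta\ne0$, then $\eta'/\eta$ is a constant or a first integral.

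Here is the triple point theorem in the form we need.

\begin{lemma}\label{triple}
Let $U_1,U_2,U_3$ be non-negative integrable functions on $Y$ with $U_iU_j=0$ for $i\ne j$. Assume that $\Delta U_i\,dV=\sigma-g_i\,dV$, where $\sigma$ is a positive measure and $0\le g_i\in L^1$. Then $\sigma$ is absolutely continuous with respect to $\gamma=(g_1+g_2+g_3)\,dV$.
\end{lemma}
\emph{Proof.} Suppose not. By differentiation of measures, there is a point, which we take as the origin of a chart, such that $\gamma(B_r)=o(\sigma(B_r))$ and $\sigma(B_r)\ge cr^{2k}$ for small $r$. The functions
$$n_i(r)=\int_{B_r}U_i\,dV+r^2\sigma(B_r)$$
are non-decreasing, and their product is bounded below by a power of $r$. So there are $c'>0$ and $r_j\to0$ such that $n_i(r_j/2)\ge c'n_i(r_j)$ for $i=1,2,3$.

On the unit ball, the functions $r_j^{2k}U_i(r_jz)/n_i(r_j)$ are bounded in $L^1$. Their Laplacians for the rescaled metrics have bounded mass, and these metrics converge smoothly to a flat one. After extraction, the functions converge in $L^1_{loc}$ and almost everywhere to functions $V_i\ge0$ such that
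$$V_iV_l=0\quad(i\neq l),\qquad \Delta V_i=t_i\sigma_\infty .$$
Here $\sigma_\infty$ is the limit of the dilates of $\sigma/\sigma(B_{r_j})$, and $t_i=\lim r_j^2\sigma(B_{r_j})/n_i(r_j)$. We have $\int_{B_{1/2}}V_i+t_i\sigma_\infty(\overline B_{1/2})\ge c'$, so no $V_i$ is zero.

If $t_i=0$, then $V_i$ is harmonic, hence positive everywhere, and the two other functions vanish. So all the $t_i$ are positive. Then $V_2/t_2-V_3/t_3$ is harmonic and vanishes on $\{V_1>0\}$, which has positive measure. It therefore vanishes identically. Since $V_2V_3=0$, we get $V_2=0$, a contradiction. $\Box$

\subsection{The cone $\CC$}

\begin{defi}
A diffuse current $T\ne0$ on $Y$ is \emph{isotropic} if there are models $Y_n$ and nef classes $\beta_n\ge\{T\}$ on $Y_n$ such that
$$\varepsilon_n:=(\beta_n\cdot\omega^{k-1})\,q(\beta_n,\beta_n)\longrightarrow0.$$
\end{defi}

In that case $q(\beta_n,\beta_n)\to0$, since $\beta_n\cdot\omega^{k-1}\ge\|T\|$. The current $T$ remains isotropic on any model, with any K\"ahler form $\omega'$. Indeed $\{\omega'\}\le C\{\omega\}$ for some $C$, and in a product of nef classes one can replace the factors $\omega'$ by $C\omega$ one at a time.

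Until the end of Section \ref{structure}, $T$ is isotropic and $\|T\|=1$. Let $\CC$ be the set of diffuse currents $R$ for which there is a constant $C$ such that $\{R\}\le C\{T\}$ on every model. It is a convex cone, and it contains any positive closed current which is smaller than one of its elements.

\begin{lemma}\label{class}
If $R\in\CC$, then $\{R\}=\|R\|\{T\}$ on every model.
\end{lemma}
\emph{Proof.} Put $c=\|R\|$ and $a=\{R\}-c\{T\}$. On $Y_n$, (B) gives $q(\{R\},\{R\})\ge0$ and
$$0\le q(\{R\},\{T\})\le Cq(\{T\},\{T\})\le Cq(\{T\},\beta_n)\le Cq(\beta_n,\beta_n).$$
Hence $q(a,a)\ge-2cCq(\beta_n,\beta_n)$ on $Y_n$. Letting $n\to\infty$, we deduce from (C) that $a=0$ on $Y$. The same argument shows that $\{R\}$ is proportional to $\{T\}$ on any model. Pushing forward to $Y$ shows that the factor is $c$. $\Box$

\begin{lemma}\label{limit}
Let $R'+\sum a_i[D_i]$ be the Siu decomposition of a weak limit of currents $R_j\in\CC$, with $R'$ diffuse and $a_i>0$. Then $R'\in\CC$, and there is $C$ such that $a_i\{D_i\}\le C\{T\}$ on every model.
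\end{lemma}
\emph{Proof.} Let $C=\lim\|R_j\|$. On a given model, the $R_j$ have a limit value of class $C\{T\}$, by Lemma \ref{class}. This limit value is larger than $R'$ and than each $a_i[D_i]$. $\Box$\\

Let $\WW$ be the space of real integrable functions $w$ such that $dd^cw=R-R'$ with $R,R'\in\CC$. By Lemma \ref{class} and (A), this equality then holds on every model. Put $\chi(t)=\sqrt{1+t^2}$ and
$$\widehat R_w=2(R+R')+dd^c\chi(w).$$
Locally $w=\psi-\psi'$, where $\psi,\psi'$ are potentials of $R,R'$. Regularizing them by convolution and using $|\chi'|\le1$, we obtain
\begin{equation}\label{hat}
\chi''(w)\,dw\wedge d^cw\le\widehat R_w,\qquad\pm dd^cw\le\widehat R_w,
\end{equation}
first for the regularizations and then, by Fatou's lemma, in the limit. Since $\chi\ge0$, the Lelong numbers of $\widehat R_w$ are at most those of $2(R+R')$. All this holds on every model, so $\widehat R_w\in\CC$. In particular, $dw$ is square integrable on each set $\{|w|\le M\}$.

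\begin{proposition}\label{closed}
Let $w=(w_1,\dots,w_m)\in\WW^m$ and $0\le\Phi\in C_c^\infty(\R^m)$. Then $\Omega=\Phi(w)\,dw_1\wedge d^cw_1$ belongs to $\CC$.
\end{proposition}
\emph{Proof.} By (\ref{hat}), it suffices to show that $\Omega$ is closed. We may assume that the classes $\beta_n$ are K\"ahler. Write $dd^cw_i=R_i-R_i'$, with $C=\sum\|R_i'\|>0$.

We work on $Y_n$. Let $\beta$ be a K\"ahler form in the class $C\beta_n$. Adding to $\sum R_i'$ a positive closed current of class $C(\beta_n-\{T\})$, we get a current $\beta+dd^c\psi_0$. The functions $\psi_0$ and $\psi_i=\psi_0+w_i$ are $\beta$-psh. Subtracting a constant from $\psi_0$, we make all of them negative.

Fix $M\ge1$. By \cite{BK}, there are smooth $\beta$-psh functions $\psi_i^j$ decreasing to $\max(\psi_i,-M)$. The limits are bounded, so the convergence also holds in $W^{1,2}(Y_n)$. Set
$$v_i=\psi_i^j-\psi_0^j\quad(1\le i\le m),\qquad v_{m+1}=\frac1M\sum_{i=0}^m\psi_i^j,\qquad Q=\sum_{i=0}^m(2\beta+dd^c\psi_i^j).$$
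Then $\pm dd^cv_i\le Q$ for all $i$, and
$$\widehat Q:=(m+2)Q+\sum_{i=1}^{m+1} dd^c\chi(v_i)\ \ge\ Q+\sum_{i=1}^{m+1}\chi''(v_i)\,dv_i\wedge d^cv_i.$$
The class of $\widehat Q$ is a fixed multiple of $\beta_n$. Choose $\vartheta\in C_c^\infty((-1,1))$ equal to $1$ near $0$, and let
$$\Omega^j=\vartheta(v_{m+1})\,\Phi(v_1,\dots,v_m)\,dv_1\wedge d^cv_1 .$$

Below, $A$ denotes constants independent of $n,M,j$. The form $d\Omega^j$ is a sum, with bounded coefficients, of terms $\gamma\wedge B$ and their conjugates. Here $\gamma$ is a $(1,0)$-form with $i\gamma\wedge\bar\gamma\le A\widehat Q$, and $B$ is a real $(1,1)$-form with $\pm B\le A\widehat Q$.

At a point where $Y_n\to Y$ is an isomorphism, diagonalize $\widehat Q$ with respect to $\omega$, with eigenvalues $s_1\ge s_2\ge\dots$. We have $|\gamma_a|\le A\sqrt{s_a}$ and $|B_{b\bar c}|\le A\sqrt{s_bs_c}$. Only the indices $a\ne b$ contribute to $\gamma\wedge B$, so $|d\Omega^j|\le A\sqrt{s_1}\sqrt{s_1s_2}$. Therefore
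$$\int_Y|d\Omega^j|\,dV\le A\Big(\int\widehat Q\wedge\omega^{k-1}\Big)^{1/2}\Big(\int\widehat Q^2\wedge\omega^{k-2}\Big)^{1/2}\le A\sqrt{\varepsilon_n}.$$
For a test form $\phi$ on $Y$, Stokes' formula on $Y_n$ gives $|\int\Omega^j\wedge d\phi|\le A\sqrt{\varepsilon_n}\,\|\phi\|_\infty$.

Where $\sum\max(\psi_i,-M)>-M$, all the $\psi_i$ are larger than $-M$. Hence $\Omega^j$ tends in $L^1$ to $\vartheta(\sum\psi_i/M)\,\Omega$. This form tends to $\Omega$ as $M\to\infty$, by dominated convergence. We conclude by letting $n\to\infty$. $\Box$

\subsection{The space $\HH$}

Let $\mathcal A$ be the set of functions $F(w_1,\dots,w_m)$, where $w_i\in\WW$, $F$ is smooth, and for each $i$ the derivative $\partial F/\partial t_i$ vanishes for $|t_i|$ large. It is an algebra of bounded functions in $W^{1,2}(Y)$, stable under composition with smooth maps. Let $\HH$ be its closure in $W^{1,2}(Y)$, and let $\HH_b=\HH\cap L^\infty$.

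Since $\HH$ is weakly closed, it is stable under composition with Lipschitz maps $\R^m\to\R$. In particular, $\HH_b$ is an algebra. The space $\HH$ contains the truncations $[w]_M=\max(-M,\min(w,M))$ of the elements of $\WW$, and hence it contains $\WW\cap W^{1,2}$.

\begin{corollary}\label{energy}
If $u\in\HH$ and $0\le a\in\HH_b$, then $a\,du\wedge d^cu\in\CC$.
\end{corollary}
\emph{Proof.} By Lemma \ref{limit}, we can pass to limits in $L^1$. So we may take $a,u\in\mathcal A$, and multiply by a cut-off function of $w$. The form is then $\sum\Phi_{ij}(w)\,dw_i\wedge d^cw_j$, with $\Phi_{ij}=\Phi_{ji}$ of compact support. By polarization and Proposition \ref{closed}, it is a difference of elements of $\CC$. Being positive, it lies in $\CC$. $\Box$

\section{Structure of the space $\HH$}\label{structure}

We assume in this section that the isotropic current $T$ has no first integral. A non-zero holomorphic $1$-form $\eta$ is called \emph{special} if $\eta\wedge T=0$ and the class of $\mathrm{Re}\,\eta$ lies in $H^1(Y,\mathbb Q)$. We will prove the following statement.

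\begin{theorem}\label{two}
Assume that there is no special form. Let $\Gamma$ be a finite group of automorphisms of $Y$ preserving $T$. Then $\Gamma$ has a subgroup of index at most $2$ which fixes every closed current $S$ with $0\le S\le T$.
\end{theorem}

\subsection{Dependence of the functions}

\begin{proposition}\label{dependent}
For all $u,v\in\HH$, we have $du\wedge dv=0$ almost everywhere.
\end{proposition}
\emph{Proof.} Assume that $U=(u,v)$ has rank two on a set $E$ of positive measure. We construct a divisor through almost every point of $E$, and then a first integral.

Let $\nu$ be the image of $|du|^2dV$ by $U$. For $y$ outside a Lebesgue null subset of $\R^2$, we have $\nu(B(y,r))=O(r^2)$. The map $U$ agrees with $C^1$ maps outside sets of arbitrarily small measure, so the preimage in $E$ of a null set is null. Thus almost every $x\in E$ has the following properties:
\begin{itemize}
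\item $\nu(B(U(x),r))=O(r^2)$;
\item $U$ is approximately differentiable and $du$ is approximately continuous at $x$;
\item the Lelong number of $T$ at $x$ is zero.
\end{itemize}
Fix such a point. Take $0\le\rho\in C_c^\infty(\R^2)$ equal to $1$ on a large disk, and let
$$R_r=r^{-2}\rho\big((U-U(x))/r\big)\,du\wedge d^cu\in\CC .$$
These currents have bounded mass, and the mass of $R_r$ in $B(x,r)$ is at least $cr^{2k-2}$. By Lelong's monotonicity formula, any limit value $R'+\sum a_i[D_i]$ as $r\to0$ has a positive Lelong number at $x$.

We have $R'\in\CC$ by Lemma \ref{limit}. Lemma \ref{class}, applied on the blow-up of $x$, shows that $R'$ has zero Lelong number at $x$. So $x$ lies on one of the $D_i$.

Since $E$ has positive measure, we obtain a constant $C$ and an uncountable set $\mathcal D$ of prime divisors $D$ such that $\{D\}\le C\{T\}$ on every model. Fix $n$ with $C^2q(\beta_n,\beta_n)<1$. We may assume that all the elements of $\mathcal D$ have the same class $a$ on $Y_n$.

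The prime divisors of class $a$ form an infinite scheme of finite type, so they contain an irreducible algebraic one-parameter family $(D_b)$. Averaging the currents $[D_b]$ for a non-atomic measure gives a diffuse current of class $a$. Hence, by (B),
$$0\le q(a,a)\le Cq(a,\beta_n)\le C^2q(\beta_n,\beta_n)<1.$$
The integer $q(a,a)$ is therefore zero. It follows that distinct prime divisors of class $a$ do not meet in the open set where $Y_n\to Y$ is an isomorphism. So the $D_b$ are the fibers of a rational map $\pi$ onto a smooth projective curve $B$, and all but finitely many elements of $\mathcal D$ are among them.

On any model where $\pi$ is holomorphic, all but finitely many fibers are prime divisors $D_b$. The class of a fiber is thus at most $C\{T\}$. If $\omega_B$ is an area form on $B$, this means that $\pi^*\omega_B$ defines an element of $\CC$. By Lemma \ref{class}, $\{T\}$ is proportional to $\{\pi^*\omega_B\}$ on such a model, so $T\wedge\pi^*\omega_B=0$. The non-constant rational functions on $B$ then give first integrals, a contradiction. $\Box$

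\subsection{Primitives}

For $u\in\HH$, put $Z_c=d\mathbf 1_{\{u>c\}}$, a current of degree one. We use the coarea formula in the following form. For almost every $c$, $Z_c$ is an integral cycle of dimension $2k-1$, carried by $\{u=c\}$, with unit conormal $du/|du|$. If $|Z_c|$ is its mass measure, then $\int|Z_c|\,dc$ is a constant multiple of $|du|\,dV$.

\begin{proposition}\label{exact}
Assume that there is no special form. Then $a\,du\in d\HH$ for all $a\in\HH_b$ and $u\in\HH$.
\end{proposition}
\emph{Proof.} The space $d\HH$ is closed in $L^2$. So it suffices to treat $\xi=\Phi(w)\,dw_1$, with $w\in\WW^m$ and $\Phi\in C_c^\infty(\R^m)$. This form is closed by Proposition \ref{dependent}. Write
$$\xi=d\phi+\alpha,\qquad\phi\in W^{1,2},\quad\alpha=\mathrm{Re}\,\eta,\quad\eta\text{ holomorphic}.$$
Then $dd^c\phi=dJ\xi$. After a local convolution of the $w_i$, (\ref{hat}) bounds the $(1,1)$ part of $d(\Phi(w)\,d^cw_1)$ on both sides by a fixed multiple of $\sum\widehat R_{w_i}$. In the limit, $\pm dd^c\phi\le C\sum\widehat R_{w_i}$. Hence $\phi\in\WW\cap W^{1,2}\subset\HH$. It remains to show that $\alpha=0$.

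Suppose that $\alpha\ne0$. Then $\xi\ne0$, so there is a non-constant $u\in\HH$. By Proposition \ref{dependent}, $du\wedge\alpha=0$, that is, $du=\tau\alpha$ for a real measurable function $\tau$. Changing the sign of $u$, we assume that $\{\tau>0\}$ has positive measure. The current $du\wedge d^cu$ is cohomologous to a positive multiple of $T$, and its product with $i\eta\wedge\bar\eta$ vanishes. Thus $\eta\wedge T=0$.

Away from the zeros of $\eta$, we have locally $\alpha=dt$, and $u,\tau$ are functions of $t$. So $\mathbf 1_{\{\tau>0\}}\rho(u)\,du$ is closed there, for every bounded continuous $\rho$. This form is in $L^2$, and analytic subsets have zero $W^{1,2}$ capacity, so it is closed on $Y$.

By the coarea formula, $Z_c^+=\mathbf 1_{\{\tau>0\}}Z_c$ is an integral cycle for almost every $c$, and $\alpha\wedge Z_c^+=0$. Moreover
$$\int\Big(\int Z_c^+\wedge J\alpha\wedge\omega^{k-1}\Big)dc=\int_{\{\tau>0\}}\tau|\alpha|^2dV>0 .$$
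We can therefore choose $c$ such that the class of $Z_c^+$ is not zero. This class is rational. Write it as $\{\mathrm{Re}\,\eta'\}$ with $\eta'$ holomorphic.

The form $\alpha\wedge\mathrm{Re}\,\eta'$ is exact. Its $(2,0)$ part gives $\eta\wedge\eta'=0$. As there is no first integral, $\eta'=c'\eta$ for a constant $c'$. So $\eta'$ is special, a contradiction. $\Box$

\subsection{Construction of the line}

In the rest of this section we assume that there is no special form. A \emph{character} is a continuous linear form $x$ on $\HH$ such that
$$x(F(u_1,\dots,u_m))=F(x(u_1),\dots,x(u_m))$$
for all $u_i\in\HH$ and all Lipschitz $F$. Let $\Sigma$ be the set of characters.

\begin{lemma}\label{characters}
If $u\in\HH$ is not constant, then $x(u)$ takes infinitely many values as $x$ runs over $\Sigma$.
\end{lemma}
\emph{Proof.} Let $v$ run over a countable dense subset of $\HH$ containing $u$. Choose smooth functions $v_j$ with $\|v_j-v\|_{W^{1,2}}\le2^{-j}$. Since $dv\wedge du=0$,
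$$\sum_j\int\big(|v_j-v|\,|du|+|dv_j\wedge du|\big)\,dV<\infty .$$
So, for almost every $c$ and all these $v$, we have $v_j\to v$ in $L^1(|Z_c|)$, and the mass of $dv_j\wedge Z_c$ tends to $0$. Fix such a $c$ strictly between the essential bounds of $u$. Then $Z_c\ne0$.

By \cite[4.2.25]{Fe}, $Z_c$ is a sum of indecomposable integral cycles whose mass measures add up to $|Z_c|$. Let $Z\neq0$ be one of them. For $\rho$ smooth and bounded with bounded derivative, $\rho(v)Z=\lim\rho(v_j)Z$ is closed. So $\mathbf 1_{\{v>s\}}Z$ is an integral cycle for every $s$. Since $Z$ is indecomposable, $v$ is constant $|Z|$-almost everywhere.

As $Z$ is rectifiable, its carrier contains a compact subset $K$ of positive area in a $C^1$ real hypersurface. The trace $W^{1,2}(Y)\to L^2(K)$ is continuous and commutes with Lipschitz maps. It sends our dense subset, hence all of $\HH$, to the constants. It thus defines a character $x$, and $x(u)=c$. $\Box$\\

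For $x,y\in\Sigma$, the Riesz theorem gives $h_{xy}\in\HH$, unique up to a constant, such that
$$\EE(h_{xy},v)=x(v)-y(v)\quad\text{for all }v\in\HH.$$
Put $\delta(x,y)=\EE(h_{xy},h_{xy})$, which is positive if $x\ne y$. The function $h=h_{xy}$ is bounded. Indeed, let $\tilde h$ be its truncation between $y(h)$ and $x(h)$. Then $\EE(h-\tilde h,h-\tilde h)=\EE(h,h-\tilde h)=0$.

The next lemma says that three characters span a tripod.

\begin{lemma}\label{tripod}
Let $x_1,x_2,x_3\in\Sigma$. There are numbers $\ell_i\ge0$ and functions $0\le u_i\in\HH_b$ such that, for $i\ne j$,
$$u_iu_j=0,\qquad x_i(u_i)=\ell_i,\qquad x_j(u_i)=0,\qquad h_{x_ix_j}=u_i-u_j .$$
In particular, $\delta(x_i,x_j)=\ell_i+\ell_j$.
\end{lemma}
\emph{Proof.} Let $e_1,e_2,e_3$ be unit vectors of $\R^2$ with sum zero. The bounded map $h=(h^1,h^2)=h_{x_1x_3}e_1+h_{x_2x_3}e_2$ satisfies
\begin{equation}\label{green}
\EE(h,v)=\sum_ix_i(v)\,e_i\quad\text{for all }v\in\HH.
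\end{equation}
Set $P_i=x_i(h)\in\R^2$ and $\xi=h^1dh^2-h^2dh^1$. For $v\in\HH_b$,
$$\int\langle\xi,dv\rangle\,dV=\EE(h^2,h^1v)-\EE(h^1,h^2v)=\sum_ix_i(v)\det(P_i,e_i).$$
Taking $v=1$ shows that the three determinants have sum zero. The map $P\mapsto(\det(P,e_i))_i$ is onto the plane of triples with sum zero. So, after adding a constant vector to $h$, all three determinants vanish, and $P_i=\ell_ie_i$ for some real numbers $\ell_i$.

Now $\xi$ is orthogonal to $d\HH$, and $\xi\in d\HH$ by Proposition \ref{exact}. Hence $\xi=0$. This means that the direction $N=h/|h|$ has zero approximate differential almost everywhere on $\{h\ne0\}$. For a smooth function $\rho$ on the unit circle, we get $d(\rho(N)h)=\rho(N)\,dh$, all terms being zero on $\{h=0\}$. Testing the two components of (\ref{green}) against those of $\rho(N)h$ gives
$$\int\rho(N)\,|dh|^2\,dV=\sum_{\ell_i\ne0}\ell_i\,\rho\big(\mathrm{sign}(\ell_i)\,e_i\big).$$

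The six vectors $\pm e_i$ are distinct, and the left side is non-negative for $\rho\ge0$. So $\ell_i\ge0$. Next, take $\rho\ge0$ vanishing exactly at $e_1,e_2,e_3$. Then $\rho(N)h$ has zero differential, and it is killed by $x_1$, so it is zero. Thus $h$ takes its values in the three rays $\R_+e_i$.

Put $u_i=\max(\langle h,e_i\rangle,0)$, so that $h=\sum u_ie_i$. The formula for $h_{x_ix_j}$ follows by applying to (\ref{green}) the linear form equal to $1$ on $e_i$ and to $-1$ on $e_j$. $\Box$

\begin{lemma}\label{degenerate}
In Lemma \ref{tripod}, one of the $\ell_i$ is zero.
\end{lemma}
\emph{Proof.} Assume that $\ell=\min\ell_i>0$. Let $h=u_i-u_j$ with $i\neq j$, and let $\Psi$ be a smooth function with $\Psi'$ compactly supported in $(-\ell,\ell)$. We first show that
\begin{equation}\label{true}
\Delta\Psi(h)=\Psi''(h)\,|dh|^2
\end{equation}
in the sense of distributions on $Y$. Put $b=\Psi(h)$ and $g=\Psi''(h)|dh|^2$. For $v\in\HH_b$, the function $\Psi'(h)v$ is killed by $x_i$ and $x_j$. Hence
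\begin{equation}\label{weak}
\EE(b,v)+\int gv\,dV=\EE(h,\Psi'(h)v)=0 .
\end{equation}
In particular $\int g\,dV=0$. By Corollary \ref{energy} and Lemma \ref{class}, $\Psi''(h)\,dh\wedge d^ch=dd^c\phi$ for some $\phi\in\WW$. Then $\Delta\phi=g$.

Choose smooth functions $\phi_n$ such that $\phi_n\to\phi$ almost everywhere and $\Delta\phi_n\to g$ in $L^1$. The functions $v_n=[\phi_n-b]_M$ satisfy
$$\EE(v_n,v_n)=-\int v_n\Delta\phi_n\,dV-\EE(b,v_n).$$
So they are bounded in $W^{1,2}$, and they converge weakly to $v=[\phi-b]_M$. As $b$ is bounded, $v$ is a Lipschitz function of $b$ and of a truncation of $\phi$, so $v\in\HH_b$. By (\ref{weak}) and lower semicontinuity, $\EE(v,v)\le0$. Since $M$ is arbitrary, $\phi-b$ is constant. This proves (\ref{true}).

Now take $\Psi$ odd, concave on $\R_+$, and equal to the identity near $0$. Put $U_i=\Psi(u_i)$ and $g_i=-\Psi''(u_i)|du_i|^2\ge0$. Formula (\ref{true}) reads $\Delta(U_i-U_j)=g_j-g_i$. So $\sigma=(\Delta U_i+g_i)\,dV$ does not depend on $i$.

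Kato's inequality, applied to $U_1=\max(U_1-U_2,0)$, shows that $\sigma$ is a positive measure. It is not zero, since otherwise $U_1$ would be superharmonic, hence constant, whereas $x_1(U_1)>0=x_2(U_1)$. It does not depend on $\Psi$ either: for a second choice $\widetilde\Psi$, apply (\ref{true}) to $(\Psi-\widetilde\Psi)\mathbf 1_{\R_+}$.

By Lemma \ref{triple}, $\sigma$ is absolutely continuous and carried by the set where $\max_iu_i$ belongs to the support of $\Psi''$. We can choose two functions $\Psi$ for which these supports are disjoint. Hence $\sigma=0$, a contradiction. $\Box$\\

\noindent\emph{Proof of Theorem \ref{two}.} Choose $\omega$ invariant under $\Gamma$. Then $\Gamma$ acts on $\HH$ and on $\Sigma$, and it preserves $\delta$. A closed current $S$ with $0\le S\le T$ can be written $S=\|S\|T+dd^cw$ with $w\in\WW$, and the truncations of $w$ lie in $\HH$. So it suffices to find a subgroup of index at most $2$ acting trivially on $\HH$. We may assume that $\HH\neq\R$. Then $\Sigma$ is infinite, by Lemma \ref{characters}.

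By Lemmas \ref{tripod} and \ref{degenerate}, $\delta$ is a distance on $\Sigma$, and any three points of $\Sigma$ embed isometrically in $\R$. By a theorem of Menger \cite{Me}, a metric space with this property and at least five points embeds isometrically in $\R$. The isometries of $\Sigma$ extend uniquely to $\R$, and a finite group of isometries of $\R$ has order at most $2$.

Finally, let $\gamma\in\Gamma$ act trivially on $\Sigma$, and let $u\in\HH$. Every character kills $u\circ\gamma-u$. By Lemma \ref{characters}, this function is constant, hence zero. $\Box$

\section{Extremality of the Green current}

We now consider a dominant rational map $f:X\dashrightarrow X$, and a K\"ahler form $\omega_X$ with integral class. Recall that
$$\deg_j(f^n)=\int(f^n)^*\omega_X^j\wedge\omega_X^{k-j},\qquad\lambda_j=\lim_{n\to\infty}\deg_j(f^n)^{1/n}.$$
We put $\lambda=\lambda_1$, and we assume that $\lambda^2>\lambda_2$.

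\begin{defi}\label{defgreen}
A \emph{Green current} of $f$ is a diffuse current $T\ne0$ with $f^\circ T=\lambda T$, which can be written $T=\theta+dd^cG$ with $\theta$ smooth and $\lambda^{-n}G\circ f^n\to0$ in Lebesgue measure.
\end{defi}

The usual Green currents have a potential $G=\sum_{j\ge0}\lambda^{-j}\gamma\circ f^j$, the series being convergent in $L^1$. Then $\lambda^{-n}G\circ f^n$ is the remainder of the series, so it tends to zero. The definition therefore covers the Green current of an algebraically stable map of $\PP^k$ \cite{Si}, and that of an algebraically stable surface map of small topological degree \cite{DDG}. In both cases the current gives no mass to hypersurfaces, by the same references.

We fix a Green current $T$, with $\|T\|=1$.

\subsection{First integrals and special forms}

\begin{lemma}\label{isotropic}
Let $R\ne0$ be a diffuse current on $X$ with $f^\circ R=\lambda R$. For any dominant map $p:Y\dashrightarrow X$, the current $p^\circ R$ is isotropic.
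\end{lemma}
\emph{Proof.} Choose $C$ such that $C\{\omega_X\}-\{R\}$ is K\"ahler. Let $Y_n$ be a model on which $p$ and $F_n=f^n\circ p$ are holomorphic. Since $\lambda^np^\circ R=F_n^\circ R\le F_n^*R$, the nef class $\beta_n=C\lambda^{-n}F_n^*\{\omega_X\}$ satisfies $\beta_n\ge\{p^\circ R\}$.

The class $p^*\{\omega_X\}$ is big, so $\{\omega\}$ is at most a fixed multiple of it. Hence $\varepsilon_n\le C'\lambda^{-3n}\deg_1(f^n)\deg_2(f^n)$, which tends to $0$ because $\lambda_1\lambda_2<\lambda^3$. $\Box$

\begin{proposition}\label{fibration}
Assume that $p^\circ T$ has a first integral for some dominant $p:Y\dashrightarrow X$. Then there are a rational map $\pi$ from $X$ onto a smooth projective curve $B$, with irreducible general fibers, and a map $g:B\to B$ of degree $\lambda$, such that $\pi\circ f=g\circ\pi$. Moreover $T$ is a multiple of $\pi^*\mu_g$, where $\mu_g$ is the equilibrium measure of $g$.
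\end{proposition}
\emph{Proof.} Let $K$ be the set of rational functions $\varphi$ on $X$ with $d\varphi\wedge T=0$. It contains the symmetric functions, along the fibers of $p$, of a first integral of $p^\circ T$. So $K\ne\C$. It is a field, algebraically closed in $\C(X)$, and $f^*K\subset K$. Its transcendence degree is $1$ by (\ref{prop}). This gives $B$, $\pi$ and $g$.

Take a model on which $\pi$ is holomorphic. Over the complement of a finite set, $\pi$ is a submersion with connected fibers. As $T$ is closed and $d\pi\wedge T=0$, we have $T=\pi^*\nu$ for a finite measure $\nu$. It has no atom, since $T$ is diffuse. The invariance of $T$ gives $g^*\nu=\lambda\nu$. Hence $\deg g=\lambda>1$, and $\nu$ is a multiple of $\mu_g$ by the equidistribution of preimages in dimension one. $\Box$

\begin{proposition}\label{nospecial}
Assume that no current $p^\circ T$ has a first integral. Then no current $p^\circ T$ has a special form.
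\end{proposition}
\emph{Proof.} Let $\eta$ be a special form for $T_Y=p^\circ T$. We may assume that $p$ is holomorphic. The real plane spanned by $\{\mathrm{Re}\,\eta\}$ and $\{\mathrm{Im}\,\eta\}$ is not defined over $\mathbb Q$. Otherwise the periods of $\eta$ would form a lattice, and an elliptic function of $\int\eta$ would be a first integral. The same holds for the pull-back of $\eta$ by any generically finite map.

Choose a manifold $Y_1$ and generically finite morphisms $s,t:Y_1\to Y$ such that $p\circ t=f\circ p\circ s$. Then $t^\circ T_Y=\lambda s^\circ T_Y$. By (\ref{prop}), $t^*\eta=c\,s^*\eta$ for a constant $c$. The real parts of $s^*\eta$ and of $c\,s^*\eta$ both have rational classes. By the previous paragraph, $c$ is real, hence rational.

We claim that $c^2=\lambda$. Let $\Theta=i\eta\wedge\bar\eta$. On $Y_1$, the class $\{s^*\Theta\}$ has square zero and is orthogonal to $\{s^\circ T_Y\}$. By (B) and (C), $\{s^*\Theta\}=\kappa\{s^\circ T_Y\}$ for some $\kappa>0$. It follows that $\{t^*\Theta\}=c^2\lambda^{-1}\kappa\{t^\circ T_Y\}$. Pushing these equalities forward by $s$ and $t$ respectively gives $\{\Theta\}=\kappa\{T_Y\}=c^2\lambda^{-1}\kappa\{T_Y\}$, which proves the claim.

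The kernel of $t^*-cs^*$ is a rational Hodge substructure of $H^1(Y,\mathbb Q)$, and its complexification contains $\eta$. By the first paragraph, its dimension is larger than $2$. So there is a holomorphic form $\eta'\notin\C\eta$ with $t^*\eta'=c\,s^*\eta'$. We have $\eta\wedge\eta'\ne0$, since otherwise $\eta'/\eta$ would be a first integral. Put $\Theta'=i\eta'\wedge\bar\eta'$.

Composing the correspondence $(s,t)$ with itself, we get a manifold $Y_n$ and generically finite morphisms $s_n,t_n:Y_n\to Y$ with
$$p\circ t_n=f^n\circ p\circ s_n,\qquad t_n^*\Theta=\lambda^ns_n^*\Theta,\qquad t_n^*\Theta'=\lambda^ns_n^*\Theta'.$$
The classes $\{\Theta\}$ and $\{\Theta'\}$ are nef, and at most $Cp^*\{\omega_X\}$ for some $C$. Therefore
\begin{align*}
\lambda^{2n}\deg s_n\int_Y\Theta\wedge\Theta'\wedge p^*\omega_X^{k-2}&=\int_{Y_n}t_n^*\Theta\wedge t_n^*\Theta'\wedge(p\circ s_n)^*\omega_X^{k-2}\\
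&\le C^2\deg s_n\,\deg p\,\deg_2(f^n).
\end{align*}
The integral on the left is positive, so $\lambda^2\le\lambda_2$. This is a contradiction. $\Box$

\subsection{The extremality criterion}

We can now prove our main result.

\begin{theorem}\label{main}
Let $f$ be a dominant rational self-map of a projective manifold $X$ of dimension $k\geq2$, with $\lambda_1^2>\lambda_2$. Let $T$ be a Green current of $f$. The following are equivalent.
\begin{enumerate}
\item $T$ is not extremal in the cone of positive closed currents.
\item There are a dominant rational map $\pi$ from $X$ to a smooth projective curve $B$, and a map $g:B\to B$ of degree $\lambda_1$, such that $\pi\circ f=g\circ\pi$.
\item There are such maps $\pi$ and $g$ for which $T$ is a multiple of $\pi^*\mu_g$.
\end{enumerate}
\end{theorem}
\emph{Proof.} Clearly 3 implies 2. It also implies 1, since $\mu_g$ is not a Dirac mass.

Assume 2. The current $T+\pi^*\mu_g$ is isotropic by Lemma \ref{isotropic}. By Lemma \ref{class}, on a model where $\pi$ is holomorphic, $\{T\}$ is proportional to the class of a fiber. So $T\wedge\pi^*\omega_B=0$ for an area form $\omega_B$, and $T$ has a first integral. Proposition \ref{fibration} gives 3.

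It remains to show that $T$ is extremal when 3 fails. In that case, by Propositions \ref{fibration} and \ref{nospecial}, no current $p^\circ T$ has a first integral or a special form. Let $\KK$ be the set of closed currents $S$ with $0\le S\le T$. The operator $\mathcal L=\lambda^{-1}f^\circ$ is an injective map from $\KK$ to itself.

We first show that $\mathcal L$ is onto. Take a Galois closure of the extension $\C(X)/(f^2)^*\C(X)$, with group $\Gamma$. By equivariant resolution, it is the function field of a manifold $Y$ on which $\Gamma$ acts by automorphisms. Let $p:Y\dashrightarrow X$ be the map given by the inclusion of $\C(X)$. The maps $p$, $f\circ p$ and $f^2\circ p$ are Galois, with groups $\Gamma_0\subset\Gamma_1\subset\Gamma_2=\Gamma$.

The current $T_Y=p^\circ T=\lambda^{-j}(f^j\circ p)^\circ T$ is $\Gamma$-invariant, and it is isotropic by Lemma \ref{isotropic}. Let $\KK_Y$ be the set of positive closed currents smaller than $T_Y$. By descent along $f^j\circ p$, the set of fixed points of $\Gamma_j$ in $\KK_Y$ is $p^\circ\mathcal L^j\KK$.

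By Theorem \ref{two}, $\Gamma$ acts on $\KK_Y$ through a group of order at most $2$. So two consecutive groups $\Gamma_j$ have the same fixed points. Thus $\mathcal L\KK=\KK$ or $\mathcal L^2\KK=\mathcal L\KK$. As $\mathcal L$ is injective, $\mathcal L\KK=\KK$ in both cases.

We finish as in the invertible case. Let $S\in\KK$, and choose $S_n\in\KK$ with $S=\mathcal L^nS_n$. By Lemma \ref{class},
$$S=cT+dd^cw,\qquad S_n=c_nT+dd^cw_n,$$
with $c,c_n\in[0,1]$ and $\int w_n\,dV=0$. The function $w_n+c_nG$ is $c_n\theta$-psh, and $-w_n+(1-c_n)G$ is $(1-c_n)\theta$-psh. Their means are bounded, so they are bounded above by a constant $A$ independent of $n$. Hence
\begin{equation}\label{bound}
|w_n|\le A+|G| .
\end{equation}

On a model where $F=f^n$ is holomorphic, we have
$$dd^cw=S-cT,\qquad\lambda^{-n}dd^c(w_n\circ F)=S-c_nT+E,$$
where $E$ is a real divisor contracted by $F$. So $(c-c_n)\{T\}+\{E\}=0$. Pushing forward by $F$ gives $c=c_n$, and then $E=0$ by (A). Thus $w-\lambda^{-n}w_n\circ f^n$ is constant for each $n$.

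By (\ref{bound}) and Definition \ref{defgreen}, $\lambda^{-n}w_n\circ f^n$ tends to $0$ in measure. Therefore $w$ is constant, and $S=cT$. $\Box$

\begin{corollary}\label{small}
Under the hypotheses of Theorem \ref{main}, $T$ is extremal in each of the following cases:
\begin{itemize}
\item $\lambda_1>\lambda_2$;
\item $\lambda_1$ is not an integer;
\item $X$ is a surface and $\lambda_1$ does not divide the topological degree $\lambda_2$.
\end{itemize}
In particular, the Green current of an algebraically stable map of small topological degree on a projective surface is extremal.
\end{corollary}
\emph{Proof.} If $T$ is not extremal, we have the semi-conjugacy of Proposition \ref{fibration}, and $\lambda_1=\deg g$ is an integer. The product formula of \cite{DN} gives $\lambda_2\ge\deg g\cdot\lambda_1(f|\pi)\ge\lambda_1$, where $\lambda_1(f|\pi)$ is the relative dynamical degree. On a surface, $\lambda_2$ is the product of $\deg g$ and of the degree of $f$ on a general fiber. $\Box$

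\begin{corollary}\label{plane}
Let $f$ be an algebraically stable dominant map of $\PP^2$, of degree $d\ge2$, which is not holomorphic. Its Green current is extremal if and only if $f$ does not preserve a pencil of curves on which it acts with degree $d$. It is always extremal when the union of the indeterminacy sets of the iterates is infinite.
\end{corollary}
\emph{Proof.} We have $\lambda_1=d$, and $\lambda_2<d^2$ by B\'ezout's theorem, so Theorem \ref{main} applies. A current $\pi^*\mu_g$ has continuous potentials outside the finitely many base points of $\pi$. On the other hand, the potential of $T$ is $-\infty$ at each indeterminacy point of each iterate. $\Box$

\subsection{Examples}

\noindent\emph{Example 1.} The maps $(z,w)\mapsto(w,w^3+z^2)$ and $(z,w)\mapsto(w^2,w^3+z^2)$ contract the line at infinity to the fixed point $[0:1:0]$. So they are algebraically stable on $\PP^2$, with $\lambda_1=3$. Their topological degrees are $2$ and $4$. Both Green currents are extremal, by Corollary \ref{small}. For $(z,w)\mapsto(z^3,w^2+z)$ we have $\lambda_1=3$ and $\lambda_2=6$, and the Green current $dd^c\log^+|z|$ is not extremal.\\

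\noindent\emph{Example 2.} Let $f$ be a polynomial map of $\C^2$ for which the line at infinity is attracting, and whose restriction to this line is non-constant and hyperbolic. Assume that $f$ has indeterminacy points, and that they are non-periodic points of the Fatou set of this restriction. It is proved in \cite{Vi} that $f$ is algebraically stable, and that $T=\int T_\alpha\,d\nu(\alpha)$ near infinity, where $\nu$ is a Markov measure on a subshift. The indeterminacy points have infinitely many preimages. So $T$ is extremal on $\PP^2$ by Corollary \ref{plane}, and this decomposition does not extend to $\PP^2$.\\

\noindent\emph{Example 3.} The hypothesis $\lambda_1^2>\lambda_2$ cannot be removed. For the multiplication by $2$ on an abelian surface, $\lambda_1=4$ and $\lambda_2=16$. Any translation invariant K\"ahler form satisfies the conditions of Definition \ref{defgreen}. It is not extremal, and it is not a pull-back from a curve.

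\begin{thebibliography}{DDG}
\bibitem[BK]{BK} Z. B{\l}ocki, S. Ko{\l}odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).
\bibitem[Bo]{Bo} S. Boucksom, \emph{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).
\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre, M. Jonsson, \emph{Degree growth of meromorphic surface maps}, Duke Math. J. 141 (2008).
\bibitem[DTV]{DTV} H. De Th\'elin, G. Vigny, \emph{Entropy of meromorphic maps and dynamics of birational maps}, M\'em. Soc. Math. Fr. 122 (2010).
\bibitem[DDG]{DDG} J. Diller, R. Dujardin, V. Guedj, \emph{Dynamics of meromorphic maps with small topological degree I: from cohomology to currents}, Indiana Univ. Math. J. 59 (2010).
\bibitem[DDS]{DDS} T.-C. Dinh, R. Dujardin, N. Sibony, \emph{On the dynamics near infinity of some polynomial mappings in $\C^2$}, Math. Ann. 333 (2005).
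\bibitem[DN]{DN} T.-C. Dinh, V.-A. Nguy\^en, \emph{Comparison of dynamical degrees for semi-conjugate meromorphic maps}, Comment. Math. Helv. 86 (2011).
\bibitem[DS]{DS} T.-C. Dinh, N. Sibony, \emph{Decay of correlations and the central limit theorem for meromorphic maps}, Comm. Pure Appl. Math. 59 (2006).
\bibitem[EFS]{EFS} A. Eremenko, B. Fuglede, M. Sodin, \emph{On the Riesz charge of the lower envelope of $\delta$-subharmonic functions}, Potential Anal. 1 (1992).
\bibitem[Fe]{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem[FS]{FS} J. E. Forn{\ae}ss, N. Sibony, \emph{Complex dynamics in higher dimensions}, in Complex potential theory (Montreal, 1993), Kluwer, 1994.
\bibitem[Gu1]{Gu1} V. Guedj, \emph{Courants extr\'emaux et dynamique complexe}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 407--426.
\bibitem[Gu2]{Gu2} V. Guedj, \emph{Propri\'et\'es ergodiques des applications rationnelles}, arXiv:math/0611302.
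\bibitem[Ko]{Ko} T. Koike, \emph{Holomorphic foliation associated with a semi-positive class of numerical dimension one}, arXiv:2110.04864.
\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem[Me]{Me} K. Menger, \emph{Untersuchungen \"uber allgemeine Metrik}, Math. Ann. 100 (1928).
\bibitem[Si]{Si} N. Sibony, \emph{Dynamique des applications rationnelles de $\PP^k$}, Panoramas et Synth\`eses 8 (1999).
\bibitem[TV]{TV} X. Tolsa, A. Volberg, \emph{On Tsirelson's theorem about triple points for harmonic measure}, arXiv:1608.04022.
\bibitem[Ts]{Ts} B. Tsirelson, \emph{Triple points: from non-Brownian filtrations to harmonic measures}, Geom. Funct. Anal. 7 (1997).
\bibitem[Vi]{Vi} G. Vigny, \emph{Dynamics semi-conjugated to a subshift for some polynomial mappings in $\C^2$}, arXiv:math/0609772.
\end{thebibliography}
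\end{document}
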